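\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,times}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{q}[thm]{Question}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\pa}{\partial}
\newcommand{\bt}{\mathfrak{t}}
\newcommand{\step}[1]{\vskip.08in\noindent{\em #1}}
\numberwithin{equation}{section}

\title{Lagrangian fillings and monotone Lagrangian surfaces in $\R^4$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that standard symplectic $\R^4$ contains infinitely many closed monotone Lagrangian surfaces which are smoothly isotopic and have the same Maslov and area classes, but no two of which are related by a symplectomorphism. Such a family exists for the nonorientable surface of Euler characteristic $-4k$, for every sufficiently large $k$. The surfaces are obtained by closing up exact Lagrangian fillings of a Legendrian link with one fixed cap. The cap resolves a contractible Reeb chord in the way opposite to the saddle cobordism of Ekholm, Honda and K\'alm\'an. We prove that the holomorphic disks of Maslov index one on the closed surface record the value on that chord of the augmentation induced by the filling.
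\end{abstract}

\maketitle

\section{Introduction}

Does a smooth isotopy class of closed surfaces in $\R^4$ contain only finitely many monotone Lagrangians, up to symplectomorphism and scaling? In this paper we show that the answer is no. The proof transfers to closed surfaces the method by which Ekholm, Honda and K\'alm\'an \cite{EHK} construct and distinguish exact Lagrangian fillings.

\subsection{Preliminaries}

Let $L$ be a closed Lagrangian surface in $(\R^4,\omega=d\lambda)$. It has an {\em area class} $[\lambda]\in H^1(L;\R)$ and a {\em Maslov class} $\mu\in H^1(L;\Z)$, and it is {\em monotone with constant $\kappa>0$} if $[\lambda]=\kappa\mu$. The closed connected surfaces that admit Lagrangian embeddings in $\R^4$ are the torus and the nonorientable surfaces whose Euler characteristic is a negative multiple of four \cite{Gi,Aud,Sh,Ne}.

As a model for $\R^4$ we use the symplectization
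\[
\Omega=\R\times\R^3,\qquad \lambda=s\alpha,\qquad s=e^t,\qquad \alpha=dz-y\,dx.
\]
It is the cotangent bundle of the half-plane $\{(x,s)\mid s>0\}$, with dual coordinates $(sy,z)$, and is therefore symplectomorphic to $\R^4$. We write $\Pi(t,x,y,z)=x+iy$ for the Lagrangian projection and $\F=\Z/2$.

A Legendrian link $\Lambda\subset\R^3$ is {\em graded} if it is equipped with a $\Z$-valued Maslov potential. A Legendrian isotopy is {\em simple} if the Lagrangian projection has only transverse double points throughout. As in \cite[Section 6.5]{EHK}, a Reeb chord is {\em contractible} if its length can be shrunk to zero by a simple isotopy whose limit also projects with only transverse double points.

\begin{defn}\label{def:filling}
Let $\Lambda$ be a graded Legendrian link.
\begin{enumerate}
\item A {\em graded filling} of $\Lambda$ is a Lagrangian $F\subset\Omega$ which agrees with $\R\times\Lambda$ on $\{s\ge\frac12\}$, such that $F\cap\{s\le 1\}$ is compact, $\lambda|_F$ has a primitive that vanishes on $\{s\ge\frac12\}$, and the Maslov potential of $\Lambda$ extends over $F$.
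\item A {\em cap} for $\Lambda$ is a Lagrangian $C\subset\Omega$ which agrees with $\R\times\Lambda$ on $\{s\le1\}$, such that $C\cap\{s\ge1\}$ is compact. It need not be exact.
\end{enumerate}
We write $F\cup C$ for the closed Lagrangian obtained by joining the two along $\{s=1\}$.
\end{defn}

\subsection{Two counts of disks}

Let $F$ be a graded filling and let $c$ be a Reeb chord of $\Lambda$ of degree $0$. The augmentation induced by $F$ takes the value
\begin{equation}\label{eq:aug}
\varepsilon_F(c)=\sum_A m_F(A)\,A
\end{equation}
on $c$. Here $A$ runs over the homology classes of arcs in $F$ that join the endpoints of $c$, and $m_F(A)\in\F$ counts holomorphic disks with a positive puncture at $c$ and boundary in the class $A$. These classes form a torsor over $H_1(F)$.

Now let $L$ be closed and monotone. For $\gamma\in H_1(L)$ with $\mu(\gamma)=1$, the holomorphic disks with boundary class $\gamma$ are rigid. Their number $n_L(\gamma)\in\F$ is a symplectic invariant of $L$; see Section~\ref{sub:invariance}.

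We measure both counts in the same way. If $X$ is a finite subset of a torsor over a lattice $H$, let $d(X)$ be the largest integer $m$ such that the convex hull of $X$ contains a translate of the segment $[0,mv]$ for some nonzero $v\in H$. For a formal sum $f$ as in \eqref{eq:aug} or a Laurent polynomial, $d(f)$ is $d$ of its support. Finally, $d(L)$ is $d$ of the image of $\{\gamma\mid n_L(\gamma)\neq0\}$ in $H_1(L)/\text{torsion}$. We set $d(\varnothing)=0$.

\subsection{Main results}

Our main technical result, proved in Section~\ref{sub:stretch}, identifies the two counts.

\begin{thm}\label{thm:cap}
Let $\Lambda$ be a graded Legendrian link with a contractible Reeb chord $c$ of degree $0$. After a simple isotopy of $\Lambda$, there are a constant $\kappa>0$, a connected nonorientable cap $C$, and an arc $\Gamma\subset C$ joining the endpoints of $c$, such that the following hold for every graded filling $F$ of $\Lambda$:
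\begin{enumerate}
\item $L=F\cup C$ is monotone with constant $\kappa$;
\item $n_L(\Gamma+A)=m_F(A)$ for every class $A$;
\item $d(L)\ge d(\varepsilon_F(c))$.
\end{enumerate}
Moreover, there is an integer $\chi_0$ such that $C$ can be chosen with $\chi(C)=\chi_0-4j$ for any given $j\ge0$.
\end{thm}

The saddle cobordism of \cite{EHK} creates a contractible chord as $s$ increases, and it carries one holomorphic disk with a positive puncture at that chord. The cap $C$ begins with a saddle that removes the chord instead. This {\em reverse saddle} is not exact, but it is monotone, and it carries one disk with a negative puncture at $c$. That disk closes up every disk counted by $\varepsilon_F(c)$.

In Section~\ref{sec:appl} we apply Theorem~\ref{thm:cap} to an infinite sequence of fillings and obtain the following.

\begin{thm}\label{thm:main}
There is an integer $k_0$ with the following property. For every $k\ge k_0$ and every $\kappa>0$ there are closed, connected, nonorientable Lagrangian surfaces $L_1,L_2,\ldots\subset\R^4$ of Euler characteristic $-4k$ such that:
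\begin{enumerate}
\item each $L_i$ is monotone with constant $\kappa$;
\item any two of them are related by a smooth isotopy which matches their Maslov classes and their area classes;
\item for $i\ne j$, no symplectomorphism of $\R^4$ takes $L_i$ to $L_j$.
\end{enumerate}
\end{thm}

Theorem~\ref{thm:main} should be compared with what is known for tori. All Lagrangian tori in $\R^4$ are Lagrangian isotopic \cite{DGI}, and only two monotone ones are known up to symplectomorphism and scaling: the product torus and Chekanov's torus \cite{Ch,EP}. Infinite monotone families were found by Auroux in $\R^6$ \cite{Aur} and by Vianna in $\C P^2$ \cite{Vi}; see \cite{Ke,BP} for other diffeomorphism types in higher dimensions. Nonorientable Lagrangian surfaces in toric $4$-manifolds are constructed in \cite{AG,FW}. To our knowledge, no smooth isotopy class in $\R^4$ was previously known to contain more than two inequivalent monotone Lagrangians. We emphasize that Theorem~\ref{thm:main} says nothing about tori or about $k<k_0$.

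Several ingredients come from earlier work. Infinite families of fillings were discovered by Casals and Gao \cite{CG}. The Legendrian loop that we use is of the type studied by Casals and Ng \cite{CN}, who closed up their fillings to exact surfaces in Stein manifolds; by Gromov's theorem this is impossible in $\R^4$. Newton polytopes of augmentations in characteristic two were used by Capovilla-Searle and Casals \cite{CSC}, and distinguishing monotone Lagrangians by disk counts goes back to Eliashberg and Polterovich \cite{EP}. Building Lagrangian surfaces from moves on diagrams, saddles included, is due to Sauvaget \cite{Sa} and Lin \cite{Li}, and we use Lin's exact caps.

\step{Outline of the paper.} Section~\ref{sec:lch} collects the results on fillings and augmentations that we quote. The cap is constructed in Section~\ref{sec:cap}. In Section~\ref{sec:disks} we determine its holomorphic disks and prove Theorem~\ref{thm:cap}. Section~\ref{sec:appl} contains the proof of Theorem~\ref{thm:main} and some questions.

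\section{Fillings and augmentations}\label{sec:lch}

Choose a set $\bt$ of base points, one on each component of a graded link $\Lambda$. Let $\A(\Lambda)$ be the Chekanov--Eliashberg DGA over $\F$, with an invertible generator $t_i$ for each base point. A graded filling $F$ induces an augmentation
\[
\varepsilon_F\colon\A(\Lambda)\to\F[H_1(F,\bt)].
\]
Capping paths identify the classes $A$ in \eqref{eq:aug} with a coset of $H_1(F)$ in $H_1(F,\bt)$. Since $H_1(F)$ is a direct summand, $d(\varepsilon_F(c))$ may be computed in either lattice.

The next theorem summarizes what we need from \cite[Section 6]{EHK}. The versions with homology coefficients are in \cite{Pa,CN}.

\begin{thm}\label{thm:ehk}
A graded Legendrian isotopy from $\Lambda$ to $\Lambda'$ turns a graded filling $F$ of $\Lambda$ into a graded filling $F'$ of $\Lambda'$, smoothly isotopic to the union of $F$ and the trace of the isotopy. Up to chain homotopy $\varepsilon_{F'}=\varepsilon_F\circ\Phi$, where $\Phi\colon\A(\Lambda')\to\A(\Lambda)$ is a quasi-isomorphism composed of the following maps.
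\begin{enumerate}
\item A simple isotopy induces the identity, except that a chord is multiplied by $t_i^{\pm1}$ when a base point passes one of its endpoints.
\item At a triple point, only the longest of the three chords involved can change. If all three have degree $0$, then the product of the other two is added to it.
\item At the birth or death of a pair of chords, all shorter chords are fixed.
\end{enumerate}
Furthermore, if the topmost piece of a filling $F$ is the saddle cobordism at a contractible chord $c$ of degree $0$, then $\varepsilon_F(c)$ is a monomial.
\end{thm}

If there are no chords of negative degree, then chain homotopic augmentations are equal.

The {\em rainbow closure} $\Lambda_\beta$ of a positive braid word $\beta$ on $N$ strands has a front consisting of $N$ nested eyes, with $\beta$ inserted into the upper strands. We number these strands from the inside out. In Ng's resolution \cite{Ng} there is a chord of degree $0$ just to the left of each crossing of $\beta$, and a chord of degree $1$, forming a kink, at each right cusp.

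\begin{thm}[Gao--Shen--Weng \cite{GSW}]\label{thm:gsw}
Let $\beta$ be a pure positive braid word. The crossings of $\beta$ can be resolved by saddle cobordisms in any order, and filling the resulting $N$ unknots gives a graded filling $F$ of $\Lambda_\beta$. The values of $\varepsilon_F$ on the crossings of $\beta$ are algebraically independent over $\F$.
\end{thm}

In \cite{GSW} the last assertion takes the form that $\varepsilon_F$ defines an open embedding of a torus into the augmentation variety, which is open in the affine space whose coordinates are the crossings. Each saddle attaches the usual band at a crossing, so $F$ is smoothly isotopic to the Seifert surface of the closed braid, pushed into four dimensions.

\begin{thm}[Lin \cite{Li}]\label{thm:lin}
Every Legendrian knot has an iterated stabilization that admits an exact cap.
\end{thm}

Caps are defined as in Definition~\ref{def:filling}, with no grading required. Lin's caps lie in the symplectization of $S^3$. A generic one misses the line over a point of $S^3$, and so it lies in $\Omega$.

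\section{Monotone Lagrangian caps}\label{sec:cap}

Let $C$ be a Lagrangian whose negative end is the cylinder over a graded link $\Lambda$. The form $\lambda$ vanishes on that end and the Maslov class is trivialized there, so we have relative classes $[\lambda]$ and $\mu$ in $H^1(C,\Lambda;\R)$. We call $C$ {\em monotone with constant $\kappa$} if $[\lambda]=\kappa\mu$ in this group. In this section we construct a monotone cap.

\subsection{Reverse saddles}\label{sub:reverse}

A function $Z(x,s)$ generates the Lagrangian $\{sy=\pa_xZ,\ z=\pa_sZ\}$, on which $\lambda=d(sz-Z)$. We start from the cylinder over the two Legendrian arcs
\begin{equation}\label{eq:arcs}
z=\pm\tfrac12(1-x^2),\qquad y=\mp x,
\end{equation}
which are joined by a chord of length $1$ at $x=0$. In the Lagrangian projection, the left and right quadrants at this crossing have positive Reeb sign. The top and bottom quadrants have negative Reeb sign.

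Choose smooth even functions $h(x)$ and $k(x)$, with $h'>0$ and $k'\ge0$ for $x>0$, such that
\begin{align*}
h&=x^2-1,& k&=0 &&\text{for }|x|\le\tfrac54,\\
h&=(x^2-1)^{2/3},& k&=1 &&\text{for }|x|\ge2.
\end{align*}
Define
\[
\varphi_0=\bigl(3+s(x^2-1)\bigr)^{2/3},\qquad
\varphi_1=\begin{cases}s^{2/3}h&\text{for }|x|\le\frac54,\\ \bigl(sh^{3/2}+3k\bigr)^{2/3}&\text{for }|x|\ge1.\end{cases}
\]
The function $\varphi_0$ is smooth and positive for $s<3$, and $\varphi_0=\varphi_1$ for $|x|\ge2$. Let $\psi(s)$ be a nondecreasing smooth function equal to $0$ for $s\le1$ and to $1$ for $s\ge2$, and put $\varphi=(1-\psi)\varphi_0+\psi\varphi_1$.

The function $\varphi$ is even in $x$, and $\pa_x\varphi>0$ for $x>0$. On the line $x=0$ we have $\varphi_0=(3-s)^{2/3}$ and $\varphi_1=-s^{2/3}$. Both are decreasing and $\varphi_0>\varphi_1$, so $\pa_s\varphi(0,s)<0$. Hence $\varphi$ has no critical points, and its zero set is a single U-shaped arc in $\{s>1\}$. It follows that
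\begin{equation}\label{eq:S}
S=\left\{\,sy=\tfrac34\,r\,\pa_x\varphi,\quad z=\tfrac34\,r\,\pa_s\varphi\ \middle|\ r^2=\varphi(x,s)\right\}
\end{equation}
is an embedded, simply connected surface. It is Lagrangian, with generating function $Z=r^3/2$, and its front has a cusp edge along $\{r=0\}$. The following properties can be read off from \eqref{eq:S}.
\begin{itemize}
\item[(S1)] For $s\le1$, and also for $|x|\ge2$, the surface $S$ is the cylinder over \eqref{eq:arcs}. The upper arc has $r<0$ and the lower arc has $r>0$. The primitive $sz-Z$ equals $\frac32$ on the former and $-\frac32$ on the latter.
\item[(S2)] For $s\ge2$, the surface $S$ is obtained from the cylinder over the two cusps $z=\pm\frac12h^{3/2}$ by adding $\pm3k'(x)/2s$ to the $y$-coordinate.
\item[(S3)] $S$ is invariant under $(x,y)\mapsto(-x,-y)$, and $x=0$ implies $y=0$ on $S$.
\item[(S4)] $S\cap\{x=0\}$ is an embedded arc $\Gamma$ in the plane $\{x=y=0\}$. It is asymptotic to the two ends of the chord as $s\to0$, and it bounds a region $D_\Gamma$ in this plane of $\omega$-area $\varphi(0,0)^{3/2}=3$.
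\end{itemize}
We orient $\Gamma$ as the boundary of $D_\Gamma$. Fix $q_0\ge2$ such that $|y|\le q_0$ on $S\cap\{|x|\le2\}$, and from now on restrict $S$ to $|x|\le q_0$.

Now let $c$ be a contractible chord of $\Lambda$ of degree $0$. Contract it to length $\delta^2$. Area-preserving isotopies of the plane lift to isotopies of $\R^3$ that preserve $\alpha$. We may therefore assume that, over a square about the origin which is independent of $\delta$, the link consists of the arcs $z=\pm\frac12(\delta^2-x^2)$, $y=\mp x$. Let
\[
Q=\{|x|,|y|\le\delta q_0\},\qquad\kappa=3\delta^2.
\]
As $\delta\to0$, the areas of the regions of the diagram and the lengths of the other chords stay bounded away from zero. We fix $\delta$ so small that
\begin{itemize}
\item[($*$)] every component of $\C-(\Pi(\Lambda)\cup Q)$ has area greater than $\kappa$, and every chord other than $c$ has length greater than $\kappa$.
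\end{itemize}

\begin{defn}
The {\em reverse saddle} $C_\Lambda$ at $c$ is obtained from $\R\times\Lambda$ by replacing the part over $Q$ with the image of $S$ under $(t,x,y,z)\mapsto(t,\delta x,\delta y,\delta^2z)$.
\end{defn}

This scaling multiplies $\lambda$ by $\delta^2$. We keep the notation $S,\Gamma,D_\Gamma$ for the scaled objects. By (S2), as $s\to\infty$ the surface $C_\Lambda$ approaches the cylinder over a Legendrian link $\Lambda^\natural$, at the rate $O(1/s)$ with all derivatives. The diagram of $\Lambda^\natural$ is the smoothing of $c$ that merges the two negative quadrants, whereas the saddle of \cite{EHK} merges the two positive ones.

\begin{lemma}\label{lem:monotone}
$C_\Lambda$ is monotone with constant $\kappa$, and $\mu(\Gamma)=1$.
\end{lemma}

\begin{proof}
Cut $C_\Lambda$ along the arc $\{r=0\}$. By (S1), $\lambda$ has a primitive on the cut surface which vanishes on the cylindrical part. Its values on the two sides of the cut differ by $\kappa$, with the sign such that a path from $\{r>0\}$ to $\{r<0\}$ picks up $+\kappa$.

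The Maslov potential of $\Lambda$ also extends over the cut surface, since the two halves of $S$ are graphs. The chord $c$ is a local maximum of the difference of heights and has degree $0$, so the potential takes the same value on both halves. In the front $Z=r^3/2$, a path from $\{r>0\}$ to $\{r<0\}$ passes downward through the cusp edge, which contributes $+1$ to the Maslov index. Thus $\mu$ is dual to the cut, $[\lambda]=\kappa\mu$, and $\Gamma$ crosses the cut once positively.
\end{proof}

\subsection{Closing up}\label{sub:closing}

Let $\Lambda_1$ be the $(2,1)$-torus knot of \cite[Section 8.1]{EHK}. It is an unknot whose diagram has one contractible crossing of degree $0$ and two negative kinks, and it has a graded filling by a disk. The union of this disk with the reverse saddle is a monotone M\"obius band $B$. Its asymptotic Legendrian has a diagram with two negative kinks and no other crossings, so it is an unknot with $tb=-2$. By \cite{EF} it is a single stabilization of the standard unknot, of either sign according to its orientation.

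Let $B_1,\dots,B_m$ be copies of $B$, translated into $\{s>1\}$ and rescaled in $(x,y,z)$ so that they have constant $\kappa$. Place them far from each other and from $C_\Lambda$. Then
\[
N=C_\Lambda\sqcup B_1\sqcup\dots\sqcup B_m
\]
is monotone with constant $\kappa$. It is asymptotic to the split union $\Lambda'$ of $\Lambda^\natural$ and $m$ stabilized unknots.

\begin{lemma}\label{lem:exactcap}
For a suitable $m\ge1$, the link $\Lambda'$ has a connected exact cap $E$ whose primitive vanishes on the negative end. One can replace $m$ by $m+2$ and $\chi(E)$ by $\chi(E)-4$.
\end{lemma}

\begin{proof}
We use the saddle cobordisms of \cite{EHK}, whose primitives are constant on each end. Moving upward, first join the components of $\Lambda^\natural$ into a knot $K^\natural$. Then form the connected sum with the $m$ unknots. This produces any prescribed $m$-fold stabilization of $K^\natural$, and Theorem~\ref{thm:lin} provides a cap for one of these.

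For any Legendrian knot $K$ there is a saddle with negative end $S_+S_-(K)$ and positive end the split union of $K$ with a standard unknot \cite[Section 8.2]{EHK}. A second saddle joins these two components into $K$. So a cap for $K$ yields a cap for $S_+S_-(K)$ with Euler characteristic smaller by $2$. Two more unknots require two more connected sums, which lowers $\chi(E)$ by $4$ in total. This step also ensures $m\ge1$.
\end{proof}

For $R>1$ let $X\mapsto X_R$ denote translation by $-\log R$ in the $t$-direction. It multiplies $\lambda$ by $1/R$.

\begin{lemma}\label{lem:cap}
For all large $R$ there is a connected cap $C=C(R)$ for $\Lambda$, diffeomorphic to $N\cup E$, such that:
\begin{enumerate}
\item $C$ is monotone with constant $\kappa$;
\item $C=N$ on $\{s\le R/2\}$;
\item $C(R)_R\to E$ in $C^\infty$ on $\{s\ge\frac14\}$ as $R\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
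We construct $C(R)_R$. Fix a Weinstein neighborhood of the compact surface $E\cap\{s\ge\frac15\}$, with signs chosen so that passing to the graph of a closed form $\eta$ adds $[\eta]$ to the area class. Over the annuli $E\cap\{\frac14\le s\le1\}$, the surface $N_R$ is the graph of a closed form $\eta_R=O(1/R)$. Since $N$ is monotone, $[\eta_R]=\frac\kappa R\mu$ there.

Let $\nu$ be a closed form on $E$ that represents its Maslov class. On the annuli $\eta_R-\frac\kappa R\nu=df_R$ with $f_R=O(1/R)$. Cutting off $f_R$ in $\{\frac12\le s\le1\}$, we get a closed form of size $O(1/R)$ which equals $\eta_R$ below this region and $\frac\kappa R\nu$ above it. Its graph closes up $N_R$ to an embedded Lagrangian $C'$.

We claim that $[\lambda]\in H^1(C',\Lambda;\R)$ is $O(1/R)$. Represent a basis of $H_1(C',\Lambda)$ by concatenations of three kinds of arcs.
\begin{itemize}
\item Translates of fixed arcs in a compact part of $N$ contribute $O(1/R)$.
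\item Arcs in the upper end of $N_R$ along which $x$ and $z$ are constant contribute $0$.
\item Perturbations of fixed arcs in $E$, closed or with endpoints on the negative end, contribute $O(1/R)$. This is because the primitive of $E$ vanishes on that end.
\end{itemize}

Hence the class $\frac\kappa R\mu-[\lambda]$ is $O(1/R)$. It vanishes on the pair $(N_R\cap\{s\le\frac12\},\Lambda)$, so it is represented by a closed form of size $O(1/R)$ supported in $\{s>1\}$. Adding this form gives a Lagrangian that is monotone with constant $\kappa/R$. Translating it back up gives $C$.
\end{proof}

\section{Holomorphic disks and augmentations}\label{sec:disks}

Let $J_0$ be the complex structure on $\Omega$ with global holomorphic coordinates
\[
\zeta=x+iy,\qquad w=t-\tfrac12y^2+iz.
\]
This is the $t$-invariant, $\omega$-compatible structure used in \cite{EHK}. Both $ds\wedge\alpha$ and $d\alpha=dx\wedge dy$ are nonnegative on its complex lines.

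\subsection{The count of disks of Maslov index one}\label{sub:invariance}

Let $\mathcal J$ be the space of $\omega$-compatible almost complex structures that equal $J_0$ outside a compact set. Let $L\subset\Omega$ be closed and monotone with constant $\kappa$. For $\mu(\gamma)=1$, let $\mathcal M(\gamma;J)$ be the space of $J$-holomorphic disks with boundary class $\gamma\in H_1(L)$, modulo reparametrization.

\begin{lemma}\label{lem:invariance}
For generic $J\in\mathcal J$, the union of the spaces $\mathcal M(\gamma;J)$ is finite. The number $n_L(\gamma)=\#\mathcal M(\gamma;J)\in\F$ is the same for all $J\in\mathcal J$ that are regular for the class $\gamma$. If a symplectomorphism $\phi$ of $\Omega$ takes $L$ to $L'$, then $n_{L'}(\phi_*\gamma)=n_L(\gamma)$, and hence $d(L')=d(L)$.
\end{lemma}

\begin{proof}
The function $|\zeta|^2+|w|^2$ is exhausting and plurisubharmonic for $J_0$. So for any compact family in $\mathcal J$, the disks stay in a fixed compact set. They have area $\kappa$, the least positive area of any class. Hence no bubbling can occur, and the disks are simple by \cite{La}. The expected dimension is $2+\mu(\gamma)-3=0$. The first two assertions now follow from transversality for simple disks and the usual cobordism argument.

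The space $\mathcal J$ is preserved by compactly supported symplectomorphisms. Any symplectomorphism of $\R^4$ agrees on a given compact set with a compactly supported one, by the Alexander trick and a cutoff of the Hamiltonian. This gives the last assertion.
\end{proof}

\subsection{Disks in the cap}

We consider $J_0$-holomorphic disks $v$ with boundary on $C$ and a finite, possibly empty, set of negative boundary punctures at Reeb chords of $\Lambda$. The boundary of $v$ defines a class in $H_1(C,\Lambda)$. Since $\lambda\to0$ as $s\to0$, Stokes' theorem gives
\begin{equation}\label{eq:area}
\int v^*\omega=\kappa\,\mu(\pa v)\in\kappa\Z.
\end{equation}
The region $D_\Gamma$ is such a disk. It has one puncture, at $c$, and area $\kappa$.

\begin{lemma}\label{lem:unique}
Let $R$ be sufficiently large. If $v$ has area $\kappa$, then either $v$ has no punctures and its boundary lies on one of the M\"obius bands $B_j$, or $v$ is a biholomorphism onto $D_\Gamma$.
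\end{lemma}

\begin{proof}
\step{Step 1: $v$ lies in $\{s<R/2\}$.}
The functions $x$, $y$, $z$ and $\operatorname{Re}w$ are harmonic on $v$. Hence the part of the translate $v_R$ in $\{s\ge\frac14\}$ lies in a compact set independent of $R$. There, by Lemma~\ref{lem:cap}(3), the boundary condition has uniformly bounded geometry.

Suppose that $v_R$ passes through a point with $s\ge\frac12$, and consider a ball of small fixed radius about this point. If $v_R$ leaves the ball, then the monotonicity lemma \cite{Si} bounds its area below by a constant independent of $R$. This is impossible for large $R$, since the area is $\kappa/R$. If $v_R$ stays in the ball, then its boundary lies in a disk in the Lagrangian and its area is zero, which is also impossible.

Therefore the boundary of $v$ lies on $N$. Unless we are in the first case of the lemma, it lies on $C_\Lambda$, and we assume this from now on.

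\step{Step 2: $v$ projects into $Q$.}
On $\{s\ge1\}$ we have $v^*d\alpha\le v^*\omega$. On $\{s\le1\}$ the boundary condition is a cylinder, so Stokes' theorem gives
\[
\int_{\{s\le1\}}v^*d\alpha\le\int_{\{s=1\}}v^*\alpha=\int_{\{s\le1\}}v^*\omega.
\]
(If $1$ is not a regular value, use a slightly lower level and pass to the limit.) Thus the holomorphic function $f=\zeta\circ v$ has area at most $\kappa$.

The function $f$ extends continuously over the punctures, and its boundary values lie in $\Pi(\Lambda)\cup Q$. Its degree is constant on each component of the complement of this set, and is zero by ($*$). If $f$ is nonconstant, then it is open, and so its image lies in $Q$. If $f$ is a constant outside $Q$, then $\lambda$ vanishes on $\pa v$, contradicting that $v$ has positive area. Hence $\pa v\subset S$, and all punctures are at $c$.

\step{Step 3: $v$ has exactly one puncture.}
The form $\lambda$ is exact on $S$. Each boundary arc between consecutive punctures runs from the lower strand at $c$ to the upper strand, and contributes $\kappa$ to the area by (S1). The total area is $\kappa$, so there is one puncture.

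\step{Step 4: $f\equiv0$.}
By (S3), the boundary values of $f$ avoid the two rays $\{x=0,\ \pm y>0\}$. These rays are connected and unbounded, so $f$ has degree zero over them and omits them. If $f$ were nonconstant, then near the negative puncture it would cover the corner of a quadrant of negative Reeb sign. This is the top or the bottom quadrant, and it contains an initial segment of one of the rays. This contradiction shows that $f$ is constant, and therefore zero.

Now $v$ maps to the plane $\{\zeta=0\}$ with boundary on $\Gamma$. It covers $D_\Gamma$, and it has degree one because the areas agree.
\end{proof}

\begin{lemma}\label{lem:regular}
The disk $D_\Gamma$ is regular and rigid.
\end{lemma}

\begin{proof}
By the symmetry in (S3), the linearized problem splits into its $w$-part and its $\zeta$-part. The $w$-part is the linearization of a Riemann map. It is surjective, and its kernel consists of reparametrizations.

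The $\zeta$-part is the $\bar\pa$-operator on a trivial line bundle, acting on sections that decay at the puncture. Its boundary condition is the real line of slope $\frac{3}{4s}\,r\,\pa_x^2\varphi$, computed in the unscaled model. Along $\Gamma$ this slope goes from $1$ to $-1$ and stays finite, so the line turns through $-\pi/2$. For decaying sections the loop of lines is closed at the puncture by a further rotation through $-\pi/2$. The Maslov index is then $-1$, and the operator has index $0$. A Cauchy--Riemann operator of rank one and index $0$ on a disk is an isomorphism.
\end{proof}

\subsection{Stretching the neck}\label{sub:stretch}

\begin{proof}[Proof of Theorem~\ref{thm:cap}]
Let $C$ be the cap of Lemma~\ref{lem:cap}, with $R$ as in Lemma~\ref{lem:unique}. It is nonorientable because it contains a M\"obius band. The assertion about $\chi(C)$ follows from Lemma~\ref{lem:exactcap}.

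\step{Proof of (1).}
Since $F$ is a graded filling, the area and Maslov classes of $L$ are the images of the relative classes of $C$ under $H^1(C,\Lambda)=H^1(L,F)\to H^1(L)$. So $L$ is monotone with constant $\kappa$.

\step{Proof of (2).}
Let $\gamma=\Gamma+A$; then $\mu(\gamma)=1$. Perturb $J_0$ on a compact subset of $\{s<1\}$ so that the disks counted by $\varepsilon_F(c)$ are regular. Translate $F$, together with this perturbation, downward by $\rho$. We obtain closed Lagrangians $L^\rho$ and structures $J^\rho\in\mathcal J$. The $L^\rho$ have constant area class, so they are Hamiltonian isotopic to $L$.

Consider a sequence of disks in $\mathcal M(\gamma;J^\rho)$ with $\rho\to\infty$. On such a disk, the integral of $\alpha$ over the slice $\{s=1\}$ equals the $\omega$-area below that slice, since $F$ is exact with vanishing primitive on its end. It is therefore at most $\kappa$, and so is the integral over any lower slice in the neck. This bounds the Hofer energy. The coordinates $x,y,z$ are bounded by the maximum principle, and there are no closed Reeb orbits. By SFT compactness \cite{BEHWZ}, a subsequence converges to a building with a top level on $C$, intermediate levels on $\R\times\Lambda$, and a bottom level on $F$.

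The boundary classes of the top components add up to the image of $\gamma$ in $H_1(C,\Lambda)$, which has Maslov index $1$. By \eqref{eq:area}, each nonconstant top component has positive Maslov index. Hence there is exactly one, say $v$, and it has area $\kappa$.

Suppose that $v$ were an unpunctured disk on some $B_j$. Then $v$ would be the whole building, and $\gamma$ would be an odd multiple of the core of $B_j$. But such a class has nonzero mod $2$ intersection with that core, while $\gamma$ is represented by a cycle disjoint from $B_j$. So $v=D_\Gamma$ by Lemma~\ref{lem:unique}.

The rest of the building hangs from the single puncture at $c$. A disk on $\R\times\Lambda$ with positive puncture at $c$ has $d\alpha$-area at most $\delta^2$. By ($*$) its projection to $\C$ is constant, so it is a trivial strip. Thus the building consists of $D_\Gamma$ and one disk on $F$, which has a positive puncture at $c$ and boundary class $A$.

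Both levels are regular and rigid, the top one by Lemma~\ref{lem:regular}. We now apply the gluing theorem for two-level disks at a transverse Reeb chord; see \cite[Lemma 3.13]{Ek} and \cite[Section 3]{EHK}. Exactness is used there only to obtain compactness, which we have just established. For large $\rho$, each such building glues to a unique regular element of $\mathcal M(\gamma;J^\rho)$, and all elements arise in this way. By Lemma~\ref{lem:invariance}, $n_L(\gamma)=m_F(A)$.

\step{Proof of (3).}
Since $C$ is connected and nonorientable, $H_2(L,F;\R)=H_2(C,\Lambda;\R)=0$. Hence $H_1(F;\R)\to H_1(L;\R)$ is injective. By (2), the affine map $A\mapsto\Gamma+A$ embeds the convex hull of the support of $\varepsilon_F(c)$ into the polytope that defines $d(L)$. Its linear part takes nonzero lattice vectors to nonzero lattice vectors, and (3) follows.
\end{proof}

\section{Applications}\label{sec:appl}

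It remains to find fillings to which Theorem~\ref{thm:cap} applies.

\begin{prop}\label{prop:fillings}
There are a graded link $\Lambda$, a contractible chord $c$ of degree $0$, and graded fillings $F_n$, $n\in\Z$, which are smoothly isotopic relative to $\Lambda$ and for which $d(\varepsilon_{F_n}(c))$ is unbounded.
\end{prop}

Growth of this kind is the subject of \cite{CN,CSC}. We include a proof because we need it in characteristic two, for a contractible chord, and for the invariant $d$.

\subsection{A satellite of the $(2,4)$-torus link}

Let $K\cup K'$ be the rainbow closure of $\sigma^4$, where $K$ is the inner component. Its chords are $b_1,\dots,b_4$, numbered from left to right, and the kinks $a$ on $K$ and $a'$ on $K'$. The $b_i$ are the extrema of the difference in height of the two upper strands. In particular, $b_2$ lies in the bigon between the first two crossings of the front, where $K'$ runs below $K$. The polygons with a positive corner at $a$ are the small loop bounded by the kink and five others, with words
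\begin{equation}\label{eq:words}
1+b_4b_3+b_2b_1+b_4b_1+b_4b_3b_2b_1.
\end{equation}

Identify a neighborhood of $K$ with a neighborhood of the zero section in $J^1(\R/2\pi\Z)$, preserving the contact forms. Let $\Lambda$ be obtained by replacing $K$ with the $1$-jets $K_1,K_2$ of $\pm\varrho\cos\theta$, for $\varrho>0$ small. We choose $\theta$ so that $[0,\frac{3\pi}2]$ lies on the small loop at $a$. We put base points $t_1,t_2$ for $K_1,K_2$ on that loop, and a base point $t_3$ for $K'$ on the small loop at $a'$.

Give $K_1$ and $K_2$ the Maslov potential of $K$. The chords of $\Lambda$ are as follows.
\begin{itemize}
\item There are two short chords $e_1,e_2$ between $K_1$ and $K_2$, at $\theta=0$ and $\theta=\pi$. They have degree $0$, and their positive quadrants lie along the thin band between the two copies.
\item Each $b_i$ gives two chords of degree $0$. We collect those over $b_2$ and $b_4$ into column vectors $p$ and $p'$, and those over $b_1$ and $b_3$ into row vectors $q$ and $q'$.
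\item The chord $a'$ and the four chords $a_{ij}$ over $a$ have degree $1$.
\end{itemize}
Number the copies so that $K_1$ is the lower one at $b_2$, and let $c=p_1$. This chord lies in a bigon of the front bounded by $K'$ and $K_1$. It is contracted by raising $K'$ until the bigon shrinks to a point.

The fronts of $K_1$ and $K_2$ cross twice at the zeros of $\cos\theta$, and once near each cusp of $K$. Slide the first two crossings onto the lower strands, one next to each cusp, and cancel all four by Reidemeister~II moves. This isotopy is supported away from the bigon, and it takes $\Lambda$ to the rainbow closure of
\[
\beta=(\sigma_2\sigma_1^2\sigma_2)^2.
\]
The chord $c$ becomes the chord at the second letter $\sigma_1$. Let $F_0$ be the filling of $\Lambda$ obtained from Theorem~\ref{thm:gsw} by resolving this chord first and transporting the result back along the isotopy. Write $\varepsilon_0=\varepsilon_{F_0}$.

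\begin{lemma}\label{lem:independent}
The value $\varepsilon_0(c)$ is a monomial. The values of $\varepsilon_0$ on $e_1,e_2,t_1,t_2,p_1,p_2$ are algebraically independent over $\F$.
\end{lemma}

\begin{proof}
We may shrink the bigon so much that its chord is the shortest one throughout the isotopy from $\Lambda$ to $\Lambda_\beta$. By Theorem~\ref{thm:ehk} this chord is then fixed up to a monomial factor, and $\varepsilon_0(c)$ is a monomial.

Next we compute $\pa a_{ij}$, as in \cite{NR,CN}. A polygon that lies in the thin band has a positive corner at each of its two ends, and so does not contribute. Every other polygon collapses to a polygon for $K\cup K'$ as $\varrho\to0$. Conversely, a polygon for $K\cup K'$ lifts once for each way of letting its boundary follow $K_1$ or $K_2$, where it may change copies at a corner. By \eqref{eq:words}, the matrix $(\pa a_{ij})$ equals $P+G$, where
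\[
G=I+p'q'+pq+p'q+p'q'pq
\]
and $P$ is the contribution of the small loop. The matrix $P$ is a product, in some order, of a diagonal matrix with entries $t_1^{\pm1},t_2^{\pm1}$ and two elementary matrices of opposite triangular type with entries $e_1,e_2$. Its entries generate the field $\F(e_1,e_2,t_1,t_2)$. Also, $\pa a'$ is the sum of $t_3^{\pm1}$ and an expression that does not involve $t_3$.

For the rest of the proof we identify generators with their values under $\varepsilon_0$. Then $P=G$ and $\pa a'=0$. So the field $\mathbb K$ generated by all values of $\varepsilon_0$ is generated by the eight entries of $p,p',q,q'$. The quasi-isomorphism $\A(\Lambda)\to\A(\Lambda_\beta)$ is onto in degree $0$ homology, and neither algebra has chords of negative degree. Hence $\mathbb K$ contains the values of the eight crossings of $\beta$. These are algebraically independent by Theorem~\ref{thm:gsw}, and therefore so are the entries of $p,p',q,q'$.

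The map $(p,p',q,q')\mapsto(p,G)$ between affine spaces of dimensions $8$ and $6$ is dominant. Indeed, at a point where $q=q'=0$ and $p,p'$ are linearly independent, the derivative of $G$ in the directions $(q,q')$ is the isomorphism $(q,q')\mapsto pq+p'(q+q')$. Thus the six entries of $p$ and $P=G$ are algebraically independent, which is the claim.
\end{proof}

\subsection{The loop}

Translating $\theta$ by $2\pi$ gives a loop of Legendrian links based at $\Lambda$, in which the crossings $e_1,e_2$ travel once around $K$. We carry the base points $t_1,t_2$ along with them. The degrees of the chords are constant, so the loop is graded.

For $n\in\Z$, let $F_n$ be the graded filling obtained from $F_0$ by traversing the loop $n$ times. We use the trace of the loop to identify $H_1(F_n,\bt)$ with $H=H_1(F_0,\bt)$, and put
\[
x_n=\varepsilon_{F_n}(c)\in\F[H].
\]

\begin{lemma}\label{lem:recurrence}
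There are $T\in\F[H]$ and a monomial $\Delta\in H$ such that $x_{n+1}=Tx_n+\Delta x_{n-1}$ for all $n$. The elements $T^2/\Delta$ and $x_1^2/(\Delta x_0^2)$ are algebraically independent over $\F$.
\end{lemma}

\begin{proof}
The only Reidemeister moves during the loop are triple points, which occur when some $e_i$ passes a strand that crosses the band. The chord $e_i$ is never the longest of the three, and the base points never pass its endpoints. So the loop fixes $e_1,e_2,t_1,t_2$.

The vector $p$ changes only when $e_1$, $e_2$ or a base point passes $b_2$, and each does so once. When $e_i$ passes, the three chords involved have degree $0$. By Theorem~\ref{thm:ehk}, the longer of $p_1,p_2$ acquires $e_i$ times the shorter. The copies $K_1,K_2$ are in opposite vertical order at $e_1$ and at $e_2$, so these two moves act by elementary matrices of opposite triangular type. The base points act by a diagonal matrix with entries $\tau_j=t_j^{\pm1}$. Hence the loop maps $p$ to $Mp$, where $M$ is the product of these three matrices in some order. In particular $M$ is fixed by the loop, $M_{12}\neq0$, and, after possibly interchanging $\tau_1$ and $\tau_2$,
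\[
\operatorname{tr}M=\tau_1(1+e_1e_2)+\tau_2,\qquad\det M=\tau_1\tau_2.
\]

It follows that $x_n$ is the first entry of $\varepsilon_0(M^np)$. The recurrence is the Cayley--Hamilton theorem, with $T=\varepsilon_0(\operatorname{tr}M)$ and $\Delta=\varepsilon_0(\det M)$. By Lemma~\ref{lem:independent}, $T^2/\Delta$ is a nonconstant element of the field generated by the values of $e_1,e_2,t_1,t_2$. The same lemma shows that $x_1/x_0=\varepsilon_0(M_{11}+M_{12}p_2/p_1)$ is transcendental over this field.
\end{proof}

\begin{lemma}\label{lem:growth}
The sequence $d(x_n)$, $n\in\Z$, is unbounded.
\end{lemma}

\begin{proof}
Enlarge $H$ to $\frac12H$, which does not affect whether $d(x_n)$ is bounded. Since $x_0$ and $\Delta$ are monomials, we may replace $x_n$ by $x_n/(x_0\Delta^{n/2})$ and $T$ by $T/\Delta^{1/2}$. Then
\[
x_0=1,\qquad x_{n+1}+x_{n-1}=Tx_n,
\]
and $T$ and $x_1$ are algebraically independent. Let $\mathcal P$ be the convex hull of $0$ and the support of $T$.

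\step{Case 1: $\dim\mathcal P\ge2$.}
Some edge $I$ of $\mathcal P$ does not contain $0$, and its endpoints lie in the support of $T$. Choose a linear functional whose maximum on $\mathcal P$ is attained exactly on $I$; this maximum is positive. The functional defines degrees and leading terms of Laurent polynomials, and $\deg T>0$.

Since $x_1+x_{-1}=T$, one of $x_{\pm1}$ has positive degree. After reversing $n$ if necessary, we have $\deg x_1>\deg x_0$. By induction, the degrees increase and the leading term of $x_{n+1}$ is the product of those of $T$ and $x_n$, for all $n\ge1$. Newton polytopes add under multiplication, so that of $x_n$ contains a translate of $(n-1)I$.

\step{Case 2: $\dim\mathcal P\le1$.}
Then $T$ is a nonconstant element of $\F[y^{\pm1}]$ for a primitive monomial $y$. Replacing $y$ by $y^{-1}$ if necessary, we may assume that its top degree $m$ is positive. By algebraic independence, $x_1\notin\F[y^{\pm1}]$. So $x_1$ has a nonzero component $g$ in some nontrivial coset of the subgroup generated by $y$.

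The component of $x_n$ in that coset is $gU_n$, where $U_0=0$, $U_1=1$, and $U_{n+1}+U_{n-1}=TU_n$. The top degree of $U_n$ is $m(n-1)$. If $T$ contains negative powers of $y$, then so does $U_n$ for $n\ge2$. Otherwise we reduce the recurrence modulo $y$; since $U_1=1$, no two consecutive $U_n$ have zero constant term. In both cases the Newton polytope of $U_n$ has length at least $m(n-1)$ for infinitely many $n$, and $d(x_n)\ge m(n-1)$ for these $n$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:fillings}]
In view of Lemma~\ref{lem:growth}, only the smooth isotopy remains to be shown. The closure of the positive braid $\beta$ is a fibered link, and its standard Seifert surface $\Sigma$ is a fiber \cite{St}. The filling $F_0$ is smoothly isotopic to $\Sigma$, pushed into four dimensions. Hence $F_n$ is isotopic to the pushed-in surface $\phi^n(\Sigma)$, where $\phi$ is the time-one map of an ambient isotopy that extends the loop. For a fibered link, every Seifert surface of maximal Euler characteristic is isotopic to the fiber relative to the link. So $F_n$ is isotopic to $F_0$ relative to $\Lambda$.
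\end{proof}

\subsection{Monotone surfaces}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $\Lambda$, $c$ and $F_n$ from Proposition~\ref{prop:fillings}, and let $C$ be a cap given by Theorem~\ref{thm:cap}. The simple isotopy in that theorem changes $\varepsilon_{F_n}(c)$ at most by a monomial factor.

The surfaces $F_n\cup C$ are connected and nonorientable, and they are monotone with one and the same constant. A common rescaling gives this constant any prescribed value. They are related by smooth isotopies that fix $C$. These isotopies match the Maslov and area classes, because both classes come from $H^1(C,\Lambda)$.

By Theorem~\ref{thm:cap}(3), the numbers $d(F_n\cup C)$ are unbounded. Choose a sequence $L_1,L_2,\dots$ among these surfaces on which $d$ is strictly increasing. By Lemma~\ref{lem:invariance}, no two of them are related by a symplectomorphism.

Finally, $\chi(F_n)=3-8=-5$, so $\chi(L_i)=\chi_0-5-4j$, where $j\ge0$ is arbitrary. This number is divisible by four \cite{Aud}. Hence every sufficiently negative multiple of four occurs.
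\end{proof}

\begin{rmk}
The integer $k_0$ depends on the number of stabilizations needed in Theorem~\ref{thm:lin} for the knot $K^\natural$. We have not estimated it.
\end{rmk}

We end with two questions. The method cannot apply to tori, since these bound no disks of odd Maslov index.

\begin{q}
Does Theorem~\ref{thm:main} hold with $k_0=1$?
\end{q}

\begin{q}
Are the surfaces $L_i$ isotopic through Lagrangian surfaces that are not required to be monotone?
\end{q}

\end{document}
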